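\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dist}[1]{\langle #1\rangle}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Est}{\mathrm{Est}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\xh}{\hat{x}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\eps{\epsilon}

\begin{document}

\title{Sparse Fourier Transforms at the Cost of Dense Ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a set query algorithm for Fourier measurements. It reads $O(k)$
samples and estimates given Fourier coefficients of a signal, even when $k$
far larger coefficients sit at unknown locations. We use it to reduce the
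$k$-sparse Fourier transform of length $n$ to dense transforms of length
$O(k)$. For worst-case signals and $O(\log n)$-bit arithmetic, we can:
\begin{enumerate}
\item Recover an exactly $k$-sparse integer spectrum from $O(k)$ samples in
time $O(k\log k)+k(\log\log n)^{O(1)}$. The fastest previous algorithm takes
$O(k\log n)$ samples and time. This answers a question of Bringmann, Fischer
and Nakos.
\item Find a $(1+\eps)$-approximate best $k$-term approximation of an
arbitrary spectrum from $O(k\log(n/k)+k(\log\log n)^2)$ samples in time
$O(k\log k\log(n/k))+k\log n\,(\log\log n)^{O(1)}$. The best previous bounds,
achieved by different algorithms, are $O(k\log n)$ samples and
$O(k\log n\log(n/k))$ time.
\end{enumerate}
\end{abstract}

\section{Introduction}

Many signals have only a few significant frequencies. The \emph{sparse Fourier
transform} problem asks to find them without reading the whole signal. We may
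sample
\[
x_j=\sum_{z\in\Z_n}\xh_z\,e^{2\pi\ii jz/n},\qquad j\in\Z_n,
\]
and want a $k$-sparse vector $x'$ with
\begin{equation}\label{eq:goal}
\norm{x'-\xh}_2\le(1+\eps)\,\Err_k(\xh)+n^{-c},
\qquad\text{where }\Err_k(\xh)=\min_{k\text{-sparse }u}\norm{\xh-u}_2 .
\end{equation}
Here $n$ is a power of two, $\norm{\xh}_2\le n^{O(1)}$, and $\eps,c>0$ are
constants. In the \emph{exactly sparse} case, $\xh$ is $k$-sparse with integer
entries and must be recovered exactly.

To our knowledge, the fastest algorithms are still those of Hassanieh, Indyk,
Katabi and Price~\cite{HIKP}. They take $O(k\log n)$ samples and time in the
exactly sparse case, and $O(k\log n\log(n/k))$ in general. Both bounds pay a
factor $\log n$ for a filter that keeps large frequencies from leaking into
each other. Later work lowered the number of samples in the general case, but
increased the running time~\cite{IKP,IK,Kap}.

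Bringmann, Fischer and Nakos~\cite[Question 8 and Section 3.1]{BFN} observed
that the running time of~\cite{HIKP} is not dominated by its calls to the FFT.
They asked whether the sparse transform has a fine-grained reduction to the
dense one, and whether it can be computed in $O(k\log k)$ time.

\textbf{Main results.} We give such a reduction in both cases. The algorithms
choose their samples non-adaptively and succeed with probability $9/10$ on
every input.
\begin{itemize}
\item (Theorem~\ref{thm:exact}.) The exactly sparse case takes $O(k)$ samples,
dense transforms of total length $O(k)$, and $k(\log\log n)^{O(1)}$ further
time. The number of samples is optimal. The time is $O(k\log k)$ once $\log k$
exceeds a fixed power of $\log\log n$.
\item (Theorem~\ref{thm:general}.) The general case takes
$m=O(k\log(n/k)+k(\log\log n)^2)$ samples, dense transforms of length $O(k)$
and total length $O(m)$, and $k\log n\,(\log\log n)^{O(1)}$ further time. For
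all $k\le n/2^{(\log\log n)^2}$, the number of samples matches the lower bound
$\Omega(k\log(n/k))$ for arbitrary non-adaptive linear measurements~\cite{PW}.
The time improves on~\cite{HIKP} for all $k=n^{o(1)}$.
\end{itemize}
The table omits constant factors and writes $L$ for $(\log\log n)^{O(1)}$.
\begin{center}
\begin{tabular}{llll}
Case & Reference & Samples & Time\\\hline
Exactly sparse & \cite{HIKP} & $k\log n$ & $k\log n$\\
 & Theorem~\ref{thm:exact} & $k$ & $k\log k+kL$\\\hline
General & \cite{HIKP} & $k\log n\log(n/k)$ & $k\log n\log(n/k)$\\
 & \cite{IKP} & $kL\log n$ & $kL\log^2n$\\
 & \cite{IK} & $k\log n$ & $n\log^{O(1)}n$\\
 & \cite{Kap} & $k\log n$ & $k\log^{O(1)}n$\\
 & Theorem~\ref{thm:general} & $k\log(n/k)+k(\log\log n)^2$ & $k\log k\log(n/k)+kL\log n$
\end{tabular}
\end{center}

\textbf{Techniques.} We start from Price's set query algorithm~\cite{Price}.
That paper separates locating the large coordinates from estimating them. It
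then estimates them with $O(k)$ measurements, which is too few to prevent
collisions. The collisions are cancelled during recovery. This amplifies the
noise, but only by a factor that depends on the local cluster of colliding
coordinates, and most clusters are small.

We follow the same plan with Fourier measurements. To suppress leakage by a
factor $2^{\beta}$, a filter for $k$ buckets needs about $k\beta$ samples. We
use $O(k/\beta)$ buckets, so $O(k)$ samples suffice, but up to $\beta$ large
frequencies now share a bucket. We cancel them by solving a small Toeplitz
system in each bucket. The noise at a frequency is amplified by a power of the
product of its inverse distances to its neighbors, and a first moment bound
shows that this product is usually $2^{O(\beta)}$.

So when the signal exceeds the noise by a suitable factor $2^{\Theta(\beta)}$,
every $O(k)$ samples reveal about $\beta$ bits of each of the dominant
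frequencies. With $\beta=\Theta(\log n)$ this solves the exactly sparse case.
In general we lower the signal-to-noise ratio in stages. Location at stage
$\beta$ costs roughly $k\log(n/k)/\beta$ samples, and these costs sum
geometrically.

\textbf{Related work.} Prony's method recovers a $k$-sparse spectrum from $2k$
samples in exact arithmetic, but can be very ill-conditioned. The bounds of
$O(k)$ samples and $O(k\log k)$ time were known for \emph{random} supports,
in two dimensions or for special lengths~\cite{GHIKPS,PR}. Kapralov~\cite{Kap} gave a
Fourier set query algorithm with $O(k)$ samples and $k\log^{O(1)}n$ time. Its
approximation factor is much better than ours, but its error is relative to
all the mass outside the queried set. Ours tolerates $k$ large unknown
coordinates outside that set, which is what lets us use it for location.

Several ingredients come from elsewhere. Heider, Kunis, Potts and
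Veit~\cite{HKPV} combined band-pass filters with a Prony-type method in each
band. Our estimator is a regularized form of Capon's~\cite{Capon}. Random
dilation of the spectrum and location by blocks of bits are as in~\cite{HIKP}.
Reducing the signal-to-noise ratio in $O(\log\log n)$ stages is
from~\cite{IKP}. Iterating on a sparser residual is from~\cite{GLPS}, and a
doubly exponential schedule for it appears in~\cite{BFN}. The numerical
subroutines are credited in Appendix~\ref{app:num}.

\section{Preliminaries}

\subsection{Notation and model}

We write $e(\theta)=e^{2\pi\ii\theta}$, and $\dist{\theta}$ for the distance
from $\theta$ to the nearest integer. The norm $\norm{\cdot}$ is the Euclidean
or operator norm. The vector $y_S$ agrees with $y$ on $S$ and is zero
elsewhere. Logarithms are binary.

Let $w$ be a power of two, at least a large constant, with $n\le2^w$ and
$\norm{\xh}\le2^w$. The setting of~\eqref{eq:goal} is $w=\Theta(\log n)$. We
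use a word RAM with $\Theta(w)$-bit words. Samples are supplied with absolute
error at most $2^{-Cw}$ for a large constant $C$. We write $O^*(g)$ for
$g\cdot(\log w)^{O(1)}$.

A \emph{dense transform} of length $J$ is a discrete Fourier transform of
power-of-two length $J$ on $O(w)$-bit fixed-point numbers, computed to $O(w)$
bits. The FFT does this in $O(J\log J)$ time. We count dense transforms
separately from all other time. Sparse vectors are stored in hash tables, so
time bounds hold in expectation.

\subsection{Random dilations}

\begin{lemma}\label{lem:hash}
Let $\sigma\in\Z_n$ be a uniformly random odd number and let $d\in\Z_n$ be
nonzero. Then $\Pr[\dist{\sigma d/n}\le u]\le4u$ for all $u\ge0$.
\end{lemma}
\begin{proof}
Let $n'=n/\gcd(d,n)$. Modulo $1$, $\sigma d/n$ is uniform over the $n'/2$
fractions $a/n'$ with $a$ odd. At most $2un'$ of them are within $u$ of an
integer.
\end{proof}

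\subsection{Numerical subroutines}

For $|\xi|=1$ let $v(\xi)=(1,\xi,\dots,\xi^s)^T$. For a Hermitian matrix $T$ of
order $s+1$ and $\lambda>0$, define
\[
K_{T,\lambda}(\xi)=v(\xi)^*(\lambda I+\ii T)^{-1}v(\xi).
\]
This is a Laurent polynomial in $\xi$ with exponents between $-s$ and $s$.
Appendix~\ref{app:num} proves the following.

\begin{lemma}\label{lem:num}
Suppose all inputs have magnitude $2^{O(w)}$. We can perform the following
tasks, the first two to any prescribed absolute accuracy $2^{-O(w)}$.
\begin{enumerate}
\item[(a)] Given $t$ pairs $(c_z,\theta_z)$ with $\theta_z\in[0,1)$, compute
$\sum_zc_ze(j\theta_z)$ for all $|j|\le J$, with one dense transform of length
$O(J)$ and $O^*(t+J)$ time.
\item[(b)] Given a Hermitian Toeplitz $T$ of order $s+1=O(w)$ and
$\lambda\ge2^{-O(w)}$, compute the coefficients of $K_{T,\lambda}$ and its
values at $p$ points of the unit circle, in $O^*(s+p)$ time.
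\item[(c)] Given a polynomial $P$ of degree at most $d=O(w)$, compute in
$O^*(d)$ time $2d$ complex numbers with this property: if $|\xi|=|\xi'|=1$ and
$|P(\xi')|\ge3|P(\xi)|+4$, then one of them is within $2d|\xi-\xi'|$ of $\xi$.
\end{enumerate}
\end{lemma}

\section{Set-Query Algorithm}\label{sec:sq}

We work with a residual $y=\xh-\chi$ of norm $2^{O(w)}$, where $\chi$ is a
known $t$-sparse vector. Its signal is $f(j)=\sum_zy_ze(jz/n)$.

There are two parameters, both powers of two: a size $M=O(n)$ and a precision
$\beta=O(w)$. Put $H=2^\beta$. We always take $\beta$ above a large absolute
constant, so that each fixed polynomial in $\beta$ occurring below is at most
$H$. For a sparsity $k$, which the algorithm does not need to know, define
\begin{equation}\label{eq:gamma}
\Gamma=H^{-2}\norm{y}+H^{78}\Err_k(y)+2^{-w},\qquad
\mu=\Gamma/\sqrt M,\qquad A_z=\max(|y_z|,\mu).
\end{equation}
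We have not tried to optimize constants. Our unit of cost is a
\emph{snapshot}, defined below. It takes $O(M)$ samples, dense transforms of
total length $O(M)$, and $O^*(M+t)$ time.

\begin{theorem}\label{thm:sq}
Given $L\subseteq\Z_n$, one snapshot and $O^*(M+|L|)$ further time suffice to
compute estimates $y'_z$ such that, for every $z\in L$,
\[
\Pr\bigl[|y'_z-y_z|>H^{-2}A_z\bigr]\le\frac{4k}{M}+\frac3H
\qquad\text{and}\qquad \E|y'_z-y_z|^2\le H^{35}A_z^2 .
\]
\end{theorem}

\subsection{Intuition}

Each bucket gives us a matrix $T=\sum_za_zv(\xi_z)v(\xi_z)^*$, where $a_z$ is a
known multiple of $y_z$. A few terms are large and the rest are noise. If we
knew the large terms, we could choose a vector $q$ orthogonal to all of them
except the one we want, and read $a_z$ from $q^*Tq$. The noise would grow by
the factor $\norm{q}^2$.

We do not know the large terms. However, $1/K_{T,\lambda}(\xi_z)$ is nearly as
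good an estimator, and it does not involve $q$. We only have to show that a
short $q$ exists.

\subsection{Algorithm}

Let $s=\min(M,\beta)$ and $D=M/s$. If $D=1$, we use $B=1$ bucket and the filter
$G\equiv1$. Otherwise we use $B=32D$ buckets and
\[
G(\theta)=\left(\frac{\sin(4\pi D\theta)}{4D\sin(\pi\theta)}\right)^{80\beta}
=\sum_{|j|\le160M}g_je(j\theta).
\]
The $g_j$ are nonnegative and sum to $1$, so $0\le G\le1$. When $D>1$,
\begin{equation}\label{eq:filter}
G(\theta)\ge\frac1H\ \text{ if }\dist\theta\le\frac1{2B},\qquad
G(\theta)\le\frac{H^{-80}}{\delta}\ \text{ if }\dist\theta\ge\frac{\delta}{4D}
\text{ and }\delta\ge1 .
\end{equation}
In the first case the ratio is at least $\sin(\pi/16)/(\pi/16)>0.993$, and
$0.993^{80}>1/2$. In the second case its magnitude is at most $1/(2\delta)$,
because $|\sin\pi\theta|\ge2\dist\theta$.

\textbf{Snapshots.} For odd $\sigma$ and $\tau\in\Z_n$, put
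$\theta_z=\sigma z/n\bmod1$ and $\xi_z=e(D\theta_z)$. The \emph{bucket of $z$}
is the $b\in\Z_B$ that minimizes $\dist{\theta_z-b/B}$. The snapshot
$(\sigma,\tau)$ consists of the following numbers, for every bucket $b$ and
$|\ell|\le s$:
\begin{equation}\label{eq:moments}
m_\ell=\sum_jg_je(-jb/B)f\bigl(\tau+\sigma(j+\ell D)\bigr)=\sum_za_z\xi_z^\ell,
\qquad a_z=y_z\,e(\tau z/n)\,G(\theta_z-b/B).
\end{equation}

\begin{lemma}
A snapshot can be computed to accuracy $H^{-78}2^{-w}/\sqrt M$ within the cost
stated above.
\end{lemma}
\begin{proof}
We need $F(j)=f(\tau+\sigma j)$ for $|j|\le161M$. Sample $x$ at these points
and subtract the contribution of $\chi$ by Lemma~\ref{lem:num}(a). If $D=1$,
then $m_\ell=F(\ell)$.

Otherwise, obtain the $g_j$ by one dense transform of values of $G$. For each
$0\le r<B$, the numbers
\[
u_{r,\ell}=\sum_ig_{r+iB}F\bigl(r+(32i+\ell)D\bigr),\qquad|\ell|\le s,
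\]
form a correlation of two sequences of length $O(\beta)$. All of them take
$O^*(B\beta)=O^*(M)$ time. For each $\ell$, a dense transform of length $B$
over $r$ gives $m_\ell$ for all buckets. The accuracy required is $2^{-O(w)}$.
\end{proof}

\textbf{The estimator.} Fix a bucket. From the computed values form
$T=(m_{i-j})_{0\le i,j\le s}$. Up to rounding,
$T=\sum_za_zv(\xi_z)v(\xi_z)^*$. Its \emph{Hermitian parts}
$T_1=(T+T^*)/2$ and $T_2=(T-T^*)/(2\ii)$ are Toeplitz, and have the same form
with weights $\re a_z$ and $\im a_z$.

If $T=0$, put $\rho=0$ and $\Est\equiv0$. Otherwise choose a power of two
$\rho$ with $\rho\le\max_\ell|m_\ell|\le4\rho$, so that
$\norm T\le4(s+1)\rho$, and define
\[
\Est(\xi)=\im\frac1{K_{T_1,\lambda}(\xi)}+\ii\,\im\frac1{K_{T_2,\lambda}(\xi)},
\qquad\lambda=H^{-12}\rho .
\]

\textbf{Recovery procedure.} Take one snapshot with independent uniform
$\sigma$ and $\tau$. For each $z\in L$, with bucket $b$, output
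\[
y'_z=\frac{\Est(\xi_z)}{e(\tau z/n)\,G(\theta_z-b/B)} .
\]

We apply Lemma~\ref{lem:num}(b) to $T_1/\rho$ and $T_2/\rho$ in every bucket,
which takes $O^*(M+|L|)$ time. After this scaling, Lemma~\ref{lem:cancel}
shows that $|K|\ge H^{-O(1)}$. So $\Est$ can be computed with error
$2^{-Cw}\rho$ for any constant $C$, and the slack in the bounds below absorbs
this error.

\subsection{Cancelling collisions}

\begin{lemma}\label{lem:cancel}
Let $\xi,\xi_1,\dots,\xi_r$ lie on the unit circle, with $r\le s$ and
$\xi\ne\xi_j$, and let $\kappa=\prod_j2/|\xi-\xi_j|$. Suppose
\begin{equation}\label{eq:decomp}
T=a\,v(\xi)v(\xi)^*+\sum_{j=1}^ra_jv(\xi_j)v(\xi_j)^*+E .
\end{equation}
Then $|a|\le\kappa^2(\norm T+\norm E)$. If moreover $T$ is Hermitian and the
weights are real, then for every $\lambda>0$,
\[
\left|\frac1{K_{T,\lambda}(\xi)}-\ii a\right|\le\kappa^2\,\frac{(\lambda+\norm E)^2}{\lambda}.
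\]
\end{lemma}
\begin{proof}
Write $v=v(\xi)$. Define $q$ by $q^*v(X)=\prod_j(X-\xi_j)/(\xi-\xi_j)$. Then
$q^*v=1$, $q^*v(\xi_j)=0$ and $\norm q\le\norm q_1\le\kappa$. The first claim
follows from $a=q^*(T-E)q$.

For the second, let $F=\lambda I+\ii(T-avv^*)$, $u=F^{-1}v$ and $K'=v^*u$.
Since $T-avv^*$ is Hermitian, $\re K'=\re(u^*F^*u)=\lambda\norm u^2>0$. Also
$(\lambda I+\ii T)u=(1+\ii aK')v$, which gives
\[
\frac1{K_{T,\lambda}(\xi)}=\ii a+\frac1{K'} .
\]
Finally,
\[
1=q^*Fu=q^*(\lambda I+\ii E)u\le\kappa(\lambda+\norm E)\norm u .
\]
Hence $|K'|\ge\lambda\norm u^2\ge\lambda/(\kappa^2(\lambda+\norm E)^2)$.
\end{proof}

The bound does not depend on the sizes of the colliding weights $a_j$.

\begin{lemma}\label{lem:est}
We always have $|\Est(\xi)|\le H^{13}\rho$. If the matrix of the bucket
satisfies~\eqref{eq:decomp} with complex weights and $\kappa\le H^2$, then
\[
|\Est(\xi)-a|\le H^{-7}\rho+H^{17}\norm E .
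\]
\end{lemma}
\begin{proof}
If $T\ne0$, apply Lemma~\ref{lem:cancel} to each Hermitian part with $a=0$ and
$r=0$. This gives $|\Est(\xi)|\le2(\lambda+\norm T)^2/\lambda\le H^{13}\rho$.

Now let $\eta=\norm E$. If $\eta<\rho$, Lemma~\ref{lem:cancel} applied to both
parts bounds the error by
$4\kappa^2(\lambda+\eta^2/\lambda)\le4H^4(H^{-12}\rho+H^{12}\eta)$. If
$\eta\ge\rho$, then $|\Est(\xi)|\le H^{13}\eta$ and
$|a|\le H^4(\norm T+\eta)\le H^5\eta$.
\end{proof}

\subsection{Bound on collisions and noise}

Fix $z$, and let $b$ be its bucket. Let $S$ contain the $k$ largest
coordinates of $y$. For $z'\ne z$ put
$\delta_{z'}=2D\dist{\theta_{z'}-\theta_z}$. Define the set of
\emph{neighbors} $N$ and the noise level $\nu$ by
\[
N=\{z'\in S\setminus\{z\}:\delta_{z'}\le1\},\qquad
\nu^2=\sum_{z'\notin N\cup\{z\}}|y_{z'}|^2G(\theta_{z'}-b/B)^2 .
\]
We call $\sigma$ \emph{good for $z$} if
\begin{equation}\label{eq:good}
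\sum_{z'\in N}\Bigl(1+\ln\frac1{\delta_{z'}}\Bigr)<s,\qquad
s\sum_{z'\in N}|y_{z'}|^2\le H^6\mu^2,\qquad \nu\le H^{-77}\mu .
\end{equation}
Write the computed matrix of bucket $b$ as
$T=\sum_{z'\in N\cup\{z\}}a_{z'}v(\xi_{z'})v(\xi_{z'})^*+E$. We call the
snapshot \emph{quiet for $z$} if $\norm E\le H^{-76}\mu$.

\begin{lemma}\label{lem:good}
A random $\sigma$ is good for $z$ with probability at least $1-4k/M-2/H$. For
each good $\sigma$, a uniform $\tau$ gives a quiet snapshot with probability at
least $1-1/(2H)$.
\end{lemma}
\begin{proof}
Let $\delta=\delta_{z'}$. By Lemma~\ref{lem:hash}, $\Pr[\delta\le u]\le2u/D$.
Integrating this bound and using $1/D=s/M$,
\begin{equation}\label{eq:first}
\Pr[\delta\le1]\le\frac{2s}M,\qquad
\E\Bigl[\Bigl(1+\ln\frac1\delta\Bigr)1_{\delta\le1}\Bigr]\le\frac{4s}M,\qquad
\E[\delta^{-2}1_{\delta>1}]\le\frac{4s}M .
\end{equation}
By Markov's inequality, the first condition of~\eqref{eq:good} fails with
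probability at most $4k/M$. The left side of the second has expectation at
most $2s^2\norm y^2/M\le2s^2H^4\mu^2$, so it fails with probability at most
$2s^2/H^2\le1/H$.

Consider a term of $\nu^2$. If $\delta\le1$, then $z'\notin S$. If $\delta>1$,
then $D>1$ and $\dist{\theta_{z'}-b/B}\ge\delta/(4D)$, so the filter value is at
most $H^{-80}/\delta$. Therefore
\[
\E\nu^2\le\frac{2s}M\Err_k(y)^2+\frac{4s}MH^{-160}\norm y^2\le4sH^{-156}\mu^2,
\]
and the third condition fails with probability at most $1/H$.

Now fix a good $\sigma$. Rounding contributes at most
$(s+1)H^{-78}\mu\le H^{-76}\mu/2$ to $\norm E$. By orthogonality of the
characters $\tau\mapsto e(\tau z'/n)$, each entry of the rest of $E$ has mean
square $\nu^2$. So its Frobenius norm exceeds $H^{-76}\mu/2$ with probability
at most $4(s+1)^2/H^2\le1/(2H)$.
\end{proof}

\subsection{Combining the bounds}

For location we will need the estimator to work at points near $\xi_z$ as
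well.

\begin{lemma}\label{lem:near}
Suppose $\sigma$ is good and the snapshot is quiet for $z$. Then
$\rho\le2H^3A_z$. Every $\xi$ on the unit circle with
$|\xi-\xi_z|\le H^{-22}$ satisfies
\[
\prod_{z'\in N}\frac2{|\xi-\xi_{z'}|}\le2H^{3/2}
\qquad\text{and}\qquad|\Est(\xi)-a_z|\le3H^{-4}A_z .
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:good} we have $|N|<s$, and by Cauchy--Schwarz
$\sum_{z'\in N}|y_{z'}|\le H^3\mu$. Thus
$\rho\le|y_z|+H^3\mu+\norm E\le2H^3A_z$.

For $z'\in N$ we have
$|\xi_z-\xi_{z'}|=2\sin(\pi\delta_{z'}/2)\ge2\delta_{z'}$. So at $\xi=\xi_z$
the product is at most $e^s\le H^{3/2}$. Each factor is at least $1$, so each
distance is at least $2H^{-3/2}$. Moving to $\xi$ therefore multiplies the
product by at most $(1-H^{-20})^{-s}\le2$.

Replacing $v(\xi_z)v(\xi_z)^*$ by $v(\xi)v(\xi)^*$ changes $E$ by at most
$s(s+1)H^{-22}A_z$ in norm. So~\eqref{eq:decomp} holds at $\xi$ with $a=a_z$
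and an error matrix of norm at most $H^{-21}A_z$. Lemma~\ref{lem:est} finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
The first bound follows from Lemmas~\ref{lem:good} and~\ref{lem:near}, since
$G(\theta_z-b/B)\ge1/H$.

For the second, Lemma~\ref{lem:est} gives $|y'_z|\le H^{14}\rho$. Before
rounding, orthogonality together with~\eqref{eq:filter} and~\eqref{eq:first}
gives
\[
\E|m_\ell|^2\le|y_z|^2+\frac{6s}M\norm y^2\le7sH^4A_z^2 .
\]
Summing over $\ell$, we get $\E\rho^2\le H^5A_z^2$. Hence
$\E|y'_z-y_z|^2\le H^{35}A_z^2$.
\end{proof}

\section{Applications}

We first use the estimator to locate large frequencies. The two sparse Fourier
transforms then alternate between location and set query.

\subsection{Locating the large frequencies}

Appendix~\ref{app:phase} proves the following version of the location
procedure of~\cite{HIKP}.

\begin{lemma}\label{lem:phase}
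There is a random list of $Q=O(1+(\log(2+n/M)+\log w)/\beta)$ integers with
the following property. Let $\theta$ be a multiple of $1/n$ that is known
modulo $1$ to within $1/(2DH)$. Suppose that for each $a$ in the list we
receive an estimate of $a\theta\bmod1$, and that these have error at most $1/H$
outside independent events of probability at most $1/H$ each. Then we can find
$\theta\bmod 1$ in $O^*(Q)$ time with probability at least $1-2/H$. If
$\beta<\log w$, this needs $O(\sqrt w)$ preprocessing time, shared by all
$\theta$.
\end{lemma}

\begin{lemma}\label{lem:locate}
With $O(Q)$ snapshots, $O^*(QM)$ further time and the preprocessing above, we
can compute a set of at most $256M$ frequencies that contains each $z$ with
$|y_z|\ge\mu$ with probability at least $1-4k/M-5/H$.
\end{lemma}
\begin{proof}
Draw one $\sigma$ and proceed as follows.
\begin{enumerate}
\item Take a snapshot with uniform $\tau$. In each bucket with $T\ne0$, and
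for $i=1,2$, apply Lemma~\ref{lem:num}(c) with $d=2s$ to $X^sK(X)$, where
$K=K_{T_i/\rho,\,H^{-60}}$. Project the nonzero output points onto the unit
circle. This gives at most $8sB\le256M$ \emph{candidates}.
\item For each $a$ in the list of Lemma~\ref{lem:phase}, draw a fresh $\tau$
and take the snapshots $(\sigma,\tau+\sigma a)$ and $(\sigma,\tau)$. For each
candidate $\xi$, record $1/(2\pi)$ times the argument of the ratio of the two
values $\Est(\xi)$ in its bucket.
\item For a candidate $\xi$ of bucket $b$, let $\theta_0$ be the solution of
$e(D\theta_0)=\xi$ nearest to $b/B$. Run Lemma~\ref{lem:phase} from $\theta_0$
on the recorded values to get $\theta$, and output $\sigma^{-1}n\theta\bmod n$.
\end{enumerate}
We drop any candidate for which a step is undefined. Newton iteration finds
$\sigma^{-1}\bmod n$ in $O(\log w)$ time. So the costs are as stated.

Fix $z$ with $|y_z|\ge\mu$, so that $|a_z|\ge A_z/H$. Suppose $\sigma$ is good
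and the first snapshot is quiet for $z$. We claim that some candidate in the
bucket of $z$ is within $H^{-22}$ of $\xi_z$.

By Lemmas~\ref{lem:cancel} and~\ref{lem:near},
$A_z/H\le4H^3(\norm T+\norm E)$. Hence $\rho\ge H^{-5}A_z$ and
$\norm E\le H^{-71}\rho$. In one of the Hermitian parts, the weight of $z$ has
magnitude at least $A_z/(2H)\ge H^{-5}\rho$. Let $K$ belong to this part.
Lemma~\ref{lem:cancel} at $\xi_z$ gives
\[
1/|K(\xi_z)|\ge H^{-5}-16H^{-57},\qquad\text{so}\qquad|K(\xi_z)|\le2H^5 .
\]
Now take $\xi'$ on the circle with $|\xi'-\xi_z|=H^{-24}$. Apply
Lemma~\ref{lem:cancel} at $\xi'$, with weight $a=0$ and the $|N|+1\le s$ nodes
of $N\cup\{z\}$. Here $\kappa\le4H^{25.5}$, so
\[
1/|K(\xi')|\le64H^{51-60},\qquad\text{so}\qquad|K(\xi')|\ge H^8 .
\]
Lemma~\ref{lem:num}(c) therefore outputs a point within $4sH^{-24}$ of $\xi_z$.
Projection at most doubles this distance, which proves the claim.

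For this candidate, $\dist{\theta_0-\theta_z}\le1/(2DH)$. In step 2, the two
values of $a_z$ have ratio $e(a\theta_z)$. If both snapshots are quiet,
Lemma~\ref{lem:near} estimates each with relative error at most $3H^{-3}$, so
the recorded value is within $1/H$ of $a\theta_z$ modulo $1$. Given $\sigma$,
a pair fails to be quiet with probability at most $1/H$, independently of the
other pairs. By Lemmas~\ref{lem:good} and~\ref{lem:phase}, we output $z$ except
with probability $4k/M+2/H+1/(2H)+2/H$.
\end{proof}

\subsection{Exactly sparse spectra}

\begin{theorem}\label{thm:exact}
Suppose $\xh$ is $k$-sparse, with integer real and imaginary parts. With
probability $9/10$ we can recover $\xh$ using $O(k)$ non-adaptive samples,
dense transforms of total length $O(k)$, and $O^*(k)$ further time. In
particular, the total time is $O(k\log k)+k(\log w)^{O(1)}$.
\end{theorem}
\begin{proof}
Take $\beta=2w$, so that $Q=O(1)$. We maintain an integer estimate $\chi$,
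initially zero. We clip its real and imaginary parts to $[-2^w,2^w]$. This
never spoils a correct coordinate, and it ensures $\norm y\le H$ for
$y=\xh-\chi$.

In one round we run Lemma~\ref{lem:locate} and then run Theorem~\ref{thm:sq}
three times on its output. We take medians of the real and imaginary parts,
round to integers, and add the result to $\chi$.

Suppose $y$ has at most $k'\ge1$ nonzero entries. With this sparsity
in~\eqref{eq:gamma} we have $\mu\le1$ and $H^{-2}A_z\le1/H$. So each nonzero
entry is missed with probability at most $p=4k'/M+5/H\le5k'/M$. Each listed
entry gets a wrong value with probability at most $3p^2$. The new residual
therefore has expected sparsity at most
\[
k'p+768Mp^2\le C_1k'^2/M
\]
for an absolute constant $C_1$.

Let $M_0=O(k)$ be a power of two with $M_0\ge160C_1k$, and put
\[
M_i=2^{-i}M_0,\qquad k_i=4^{-i}\,2^{1-2^i}k .
\]
Run round $i=0,1,\dots$ with size $M_i$ as long as $k_i\ge1$. If the sparsity
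before round $i$ is at most $k_i$, then afterwards it exceeds $k_{i+1}$ with
probability at most
\[
\frac{C_1k_i^2}{M_ik_{i+1}}=\frac{8C_1k}{M_0}\,2^{-i}\le\frac{2^{-i}}{20}.
\]
So with probability $9/10$ the final residual is zero. There are $O(\log w)$
rounds, each with $O(1)$ snapshots. Since $\sum_iM_i=O(k)$, the estimate has
$O(k)$ terms throughout, and the costs follow.
\end{proof}

There are $2^{\Omega(kw)}$ possible inputs and each sample has $O(w)$ bits, so
$\Omega(k)$ samples are necessary.

\subsection{General spectra}

\begin{theorem}\label{thm:general}
Fix $0<\eps\le1$. For any $\xh$, with probability $9/10$ we can compute a
$k$-sparse $x'$ with
\[
\norm{x'-\xh}\le(1+\eps)\Err_k(\xh)+2^{-w}.
\]
The algorithm uses $m=O(k\log(n/k)+k\log^2w)$ non-adaptive samples, dense
transforms of length $O(k)$ and total length $O(m)$, and $O^*(kw)$ further
time. In particular, the total time is $O(k\log k\log(n/k))+kw(\log w)^{O(1)}$.
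\end{theorem}

A \emph{round with $r$ repetitions}, for odd $r\le1000\beta$, works as follows.
Let $L$ be the union of $r$ independent outputs of Lemma~\ref{lem:locate}. Run
Theorem~\ref{thm:sq} on $L$ independently $r$ times. Return the vector $u$,
supported on $L$, of the medians of the real and imaginary parts. The
\emph{exceptional set} of the round is
\[
X=\{z\notin L:|y_z|\ge\mu\}\ \cup\ \{z\in L:|u_z-y_z|>2H^{-2}A_z\}.
\]

\begin{lemma}\label{lem:round}
If $M\ge64k$, then:
\begin{enumerate}
\item[(a)] $|y_z-u_z|\le\mu+2H^{-2}|y_z|$ for all $z\notin X$, and
$\norm{(y-u)_{\Z_n\setminus X}}\le3\Gamma$;
\item[(b)] $\E|X|=O(2^{-r/2}M)$;
\item[(c)] $\E\norm{(y-u)_X}^2\le2^{-r/2}H^{45}\Gamma^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $|L|\le256rM$, we have
$\sum_{z\in L}A_z^2\le\norm y^2+256r\Gamma^2\le2H^4\Gamma^2$.

The first part of (a) holds by definition. Outside $X$, the listed coordinates
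contribute at most $8\Gamma^2$ to the squared error. The unlisted ones
contribute at most $k\mu^2+\Err_k(y)^2\le\Gamma^2$.

At a given $z$, each location and each estimate fails with probability at most
$1/10$. So a coordinate with $|y_z|\ge\mu$ is unlisted with probability at most
$10^{-r}$. There are at most $k+\Err_k(y)^2/\mu^2\le2M$ such coordinates, and
their squared norm is at most $H^4\Gamma^2$.

Now condition on $L$ and fix $z\in L$, with estimates $y^{(1)},\dots,y^{(r)}$.
If $z\in X$, then for every $i$ at least half of the estimates other than the
$i$th have failed. This event is independent of $y^{(i)}$ and has probability
at most $(4/10)^{(r-1)/2}$. Summing over $z$ gives (b). Also
$|u_z-y_z|^2\le\sum_i|y^{(i)}-y_z|^2$, so
\[
\E\bigl[|u_z-y_z|^21_{z\in X}\bigr]\le r\,(4/10)^{(r-1)/2}H^{35}A_z^2 .
\]
Summing over $z$ gives (c).
\end{proof}

One round with $r=\Theta(\beta)$ would already shrink the residual, but it
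would cost $\beta$ times too many samples. So we first use $O(\log\beta)$
repetitions to lower the sparsity by a power of $\beta$.

\begin{lemma}\label{lem:stage}
Let $\ell=\log(2n/k)+\log w$. With probability at least $1-2/\beta^2$ we can
find an $O(k\log\beta)$-sparse $u$ with
\[
\norm{y-u}\le13H^{-2}\norm y+H^{5071}\bigl(\Err_k(y)+2^{-w}\bigr).
\]
This takes $O^*(w)$ snapshots, each of size $O(k)$, with total size
$O(k(1+\ell/\beta)\log\beta)$. The further time is $O^*(kw)$.
\end{lemma}
\begin{proof}
Run a round with precision $64\beta$, size $M\in[64k,128k)$, and
$r=O(\log\beta)$ large enough that $\E|X|\le k/\beta^5$. Call its output $u^0$.
Its value of $\Gamma$ is
\[
\Gamma_1=H^{-128}\norm y+H^{4992}\Err_k(y)+2^{-w}.
\]
Let $k'=\lfloor k/\beta^3\rfloor$. With probability at least $1-1/\beta^2$ we
have $|X|\le k'$; assume this. If $k'=0$, then $\norm{y-u^0}\le3\Gamma_1$ and we
return $u^0$.

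Otherwise, the entries of $u^0$ on $X$ might be very large. Obtain $u^1$ by
zeroing the $2k'$ largest entries of $u^0$, and let $y^1=y-u^1$. At least $k'$
of the zeroed entries lie outside $X$, and each is at least as large as any
remaining entry. Hence
\[
\norm{u^1_X}\le\norm{u^0_{\Z_n\setminus X}}\le\norm y+3\Gamma_1 .
\]
Together with Lemma~\ref{lem:round}(a), this gives
\[
\norm{y^1}\le3\norm y+6\Gamma_1,\qquad\Err_{3k'}(y^1)\le3\Gamma_1 .
\]

Run a second round on $y^1$ with precision $\beta$, sparsity $3k'$, size
$M\in[192k',384k')$ and $r=100\beta+1$. Call its output $u^2$. Its value of
$\Gamma$ satisfies
\[
\Gamma_2\le H^{-2}(3\norm y+6\Gamma_1)+3H^{78}\Gamma_1+2^{-w}.
\]
By Lemma~\ref{lem:round}(a,c), $\norm{y^1-u^2}\le4\Gamma_2$ with probability at
least $1-H^{-5}$. So $u=u^1+u^2$ satisfies the claimed bound.

The first round takes $O((1+\ell/\beta)\log\beta)$ snapshots of size $O(k)$.
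The second takes $O(\beta+\ell)$ snapshots of size $O(k/\beta^3)$. Both lists
have size $O(k\log\beta)$, so each snapshot is processed in $O^*(k)$ time. The
preprocessing of Lemma~\ref{lem:phase} occurs only if $\beta<\log w$, and then
$O^*(1)$ times.
\end{proof}

We keep the estimate sparse by an additive form of the thresholding lemma
in~\cite{Price}.

\begin{lemma}\label{lem:prune}
Let $S$ and $S'$ contain the $k$ largest coordinates of $\xh$ and $x'$, and let
$\eta=\norm{(x'-\xh)_{S\cup S'}}$. Then
$\norm{x'_{S'}-\xh}\le\Err_k(\xh)+3\eta$.
\end{lemma}
\begin{proof}
We have
$\norm{\xh_{S\setminus S'}}\le\norm{x'_{S\setminus S'}}+\eta
\le\norm{x'_{S'\setminus S}}+\eta\le\norm{\xh_{S'\setminus S}}+2\eta$.
So $\norm{\xh-\xh_{S'}}\le\Err_k(\xh)+2\eta$. The error on $S'$ adds at most
$\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume $2k\le n$, since otherwise one dense transform suffices. Let
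$R=\Err_k(\xh)+2^{-w}$ and $c=5072$. We maintain a $k$-sparse $\chi$, initially
zero. Then $y=\xh-\chi$ always has $\Err_{2k}(y)\le\Err_k(\xh)$.

A \emph{stage} runs Lemma~\ref{lem:stage} with sparsity $2k$, adds its output
to $\chi$, and keeps the $k$ largest entries. By Lemma~\ref{lem:prune}, with
probability $1-2/\beta^2$ the new residual has norm at most
\begin{equation}\label{eq:rec}
\norm y/H+H^cR .
\end{equation}
Run $c+1$ stages for each $\beta=w,w/2,\dots,\beta_1$. Here $\beta_1$ is an
absolute constant, large enough that all stages succeed with probability
$19/20$. Assume that they do.

We claim that $\norm y\le2H^{2c}R$ when we begin a value of $\beta$. This holds
at $\beta=w$, since $\norm{\xh}\le2^w$ and $R\ge2^{-w}$. By~\eqref{eq:rec},
after $c+1$ stages
\[
\norm y\le2H^{c-1}R+\frac{H^cR}{1-1/H}\le2H^cR,
\]
which is the claim for $\beta/2$. In particular all residuals have norm
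$2^{O(w)}$, so we may abort on overflow. At the end $\norm y\le C_0R$ for an
absolute constant $C_0\ge1$.

It remains to replace $C_0$ by $1+\eps$. Run one more round with
$r=500\beta+1$, for a constant $\beta$ and a size $M\ge64k$ chosen below. Here
$\Gamma\le3H^{78}C_0R$. By Lemma~\ref{lem:round}(c),
$\norm{(y-u)_X}\le C_0R/H$ with probability at least $19/20$. Then by
Lemma~\ref{lem:round}(a), every set $W$ of at most $2k$ coordinates has
\[
\norm{(y-u)_W}\le\Bigl(3H^{78}\sqrt{2k/M}+2H^{-2}+H^{-1}\Bigr)C_0R .
\]
Choose first $\beta$ and then $M/k$, depending only on $\eps$, so that this is
at most $\eps R/3$. By Lemma~\ref{lem:prune}, the $k$ largest entries of
$\chi+u$ have error at most $\Err_k(\xh)+\eps R$, as required.

Summing over the powers of two $\beta\le w$, the snapshots have total size
\[
O(k\ell)+\sum_\beta O\Bigl(k\log\beta+k\ell\,\frac{\log\beta}\beta\Bigr)
=O(k\ell+k\log^2w)=O(m).
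\]
There are $O^*(w)$ snapshots, and the vector subtracted from each has $O^*(k)$
terms. This gives the time bound. The sample positions depend only on the
parameters and the random choices.
\end{proof}

\section{Conclusion and Future Work}

Cancelling collisions removes the factor $\log n$ that the algorithms
of~\cite{HIKP} spend on filtering. Up to powers of $\log\log n$, what remains is dense
transforms and $k$ further work in the exactly sparse case, or $k\log n$ in
general. A faster dense transform on the word RAM would speed up both
algorithms directly.

We do not obtain $O(k\log n)$ time for general signals. We come within
$(\log\log n)^{O(1)}$ of it when $\log k\le(\log\log n)^{O(1)}$, but for
$k=n^{\Omega(1)}$ we do not improve on the time of~\cite{HIKP}. Can the
$\log(n/k)$ dense transforms share their work? It would also be good to remove
the powers of $\log\log n$, to obtain the optimal dependence on $\eps$, and to
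bring the very large constants within a practical range.

\appendix

\section{Location from Noisy Phases}\label{app:phase}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
We maintain an interval of length $\Lambda$, with center $\theta_0$, that
contains $\theta$. Initially $\Lambda=1/(DH)$. Put
$\psi=(\theta-\theta_0)/(\Lambda H)$, so that $|\psi|\le1/(2H)$. For any integer
$c$, the multiplier $a=c/(\Lambda H)$ is an integer, and an estimate of
$a\theta$ gives an equally accurate estimate of $c\psi$ modulo $1$.

Let $\gamma=1/80$. For a suitable power of two $t\ge\max(H,w^\gamma)/4$, we
give a step that finds $\psi$ to within $1/(2tH)$. It uses $O((\log t)/\beta)$
estimates and fails with probability at most $1/t$. It lets us replace
$\Lambda$ by $\Lambda/t$.

\emph{Case $\beta\ge\gamma\log w$.} Take $t=H/4$ and $c=H/2$. Then
$|c\psi|\le1/4$, so one accurate estimate gives $\psi$ to within
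$2/H^2=1/(2tH)$.

\emph{Case $\beta<\gamma\log w$.} Let $r_0=\lceil\gamma(\log w)/\beta\rceil$,
$t=H^{r_0}\le w^{2\gamma}$ and $r=16r_0$. Draw $c_1,\dots,c_r$ uniformly from
$\{0,\dots,4tH-1\}$, once for all steps. Consider the grid of multiples of
$1/(4tH^2)$.

Fix a grid point $d$ with $1/(4tH)\le|d|\le1/H$. The number of values $c$ with
$\dist{cd}\le4/H$ is at most $(4tH|d|+2)(8/(H|d|)+1)$, which is at most a
$27/H$ fraction. So more than $r/3$ of the $c_i$ have this property with
probability at most $2^r(27/H)^{r/3}\le t^{-4}$. There are at most $8tH$ such
points $d$. Hence, except with probability $1/H$, this happens for none of
them. Assume so.

Round the $r$ estimates to multiples of $1/H$. Output any grid point $\psi'$
with $|\psi'|\le1/(2H)$ such that $c_i\psi'$ is within $2/H$ of more than $2r/3$
of the rounded estimates. Except with probability $2^rH^{-r/3}\le1/t$, fewer
than $r/3$ estimates are inaccurate. Then the grid point $\psi^*$ nearest to
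$\psi$ qualifies. Any qualifying $\psi'$ has
$\dist{c_i(\psi'-\psi^*)}\le4/H$ for more than $r/3$ indices. So
$|\psi'-\psi^*|<1/(4tH)$, and $|\psi'-\psi|\le1/(2tH)$.

There are only $H^r=t^{16}$ possible rounded inputs. We tabulate the answers
in $O(t^{19})=O(\sqrt w)$ time, after which a step takes $O^*(r)$ time.

In either case, repeat each step a large constant number of times and take the
median. Since $wH\le(4t)^{81}$, this lowers its failure probability to
$1/(wH)$. After $O(1+\log(2+n/D)/\log t)$ steps, and at most $w$, we have
$\Lambda\le1/(2n)$ and can round to $\theta$. The bound on $Q$ follows from
$\log t=O(\beta+\log w)$ and $D\ge M/\beta$. The multipliers do not depend on
$\theta$ or on the estimates.
\end{proof}

\section{Numerical Subroutines}\label{app:num}

This appendix proves Lemma~\ref{lem:num}. Outside the dense transforms we use
fixed-point numbers of $O^*(w)$ bits. An arithmetic operation on them takes
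$O^*(1)$ time. So does evaluating $e(\theta)$ or an argument, since these need
only polylogarithmically many arithmetic operations in the
precision~\cite{Brent}. By the FFT, multiplying polynomials of degree $d=O(w)$
takes $O^*(d)$ time.

\subsection{Polynomial arithmetic}

\begin{lemma}\label{lem:poly}
Let $d=O(w)$, let $p_1,\dots,p_d$ have magnitude $w^{O(1)}$, and let all other
inputs have magnitude $2^{O^*(w)}$. In $O^*(d)$ time we can compute, to any
accuracy $2^{-O^*(w)}$, the polynomial $\prod_i(X-p_i)$, the values at the
$p_i$ of a polynomial of degree at most $d$, and the moments $\sum_ic_ip_i^j$
for $0\le j\le d$.
\end{lemma}
\begin{proof}
Use product trees, remainder trees and Newton inversion of power
series~\cite[Chapters 9 and 10]{GG}. The moments are the coefficients of
$\sum_ic_i/(1-p_iX)$, which we add up along the product tree.

These algorithms have $O(\log^2d)$ layers of polynomial additions,
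multiplications, truncations and reversals, with total degree $O(d)$ per layer.
They need no scalar division. The $j$th coefficient of the reciprocal of a
product of at most $d$ factors $1-p_iX$ has magnitude at most
$\binom{d+j}{j}\max_i|p_i|^j$. So all subproducts, truncated reciprocals,
numerators, quotients and remainders have coefficients $2^{O^*(w)}$. Each layer
therefore multiplies the error by $2^{O^*(w)}$, and $O^*(w)$ bits suffice.
\end{proof}

\subsection{Evaluating a sparse signal}

We spread each frequency onto a grid, as in~\cite{DR,IKP}. Doing this for
$\Theta(w)$ frequencies at a time avoids a cost of $w$ per frequency.

\begin{proof}[Proof of Lemma~\ref{lem:num}(a)]
If $J\le w$, the sums are moments of the points $e(\pm\theta_z)$. We apply
Lemma~\ref{lem:poly} to groups of $J$ points.

Otherwise let $J'\in[16J,32J)$ be a power of two, and let $d=Cw$ for a large
constant $C$. Write $J'\theta_z=u_0+p_z$, where $u_0$ is a multiple of $d$ and
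$p_z\in[0,d)$. Let $\Phi(Y)=\prod_{u=0}^{d-1}(Y-u)$, and let $\ell_u$ be the
Lagrange polynomials for the nodes $0,\dots,d-1$. On $[0,d]$ we have
$|\Phi|\le d!$ and $|\ell_u|\le d2^d$.

For $|j|\le J$, the $d$th derivative of $p\mapsto e(j(u_0+p)/J')$ has magnitude
at most $2^{-d}$. The remainder formula for interpolation gives
\[
\Bigl|e(j\theta_z)-\sum_u\ell_u(p_z)\,e(j(u_0+u)/J')\Bigr|\le2^{1-d}.
\]
So it suffices to add $c_z\ell_u(p_z)$ to position $u_0+u\bmod J'$ of an array,
for all $z$ and $u$, and to apply one dense transform.

Split the terms into $O((t+J)/d)$ groups, each with at most $d$ terms and a
common $u_0$. For one group, $\sum_zc_z\ell_u(p_z)=W(u)/\Phi'(u)$, where
\[
W(Y)=\sum_zc_z\frac{\Phi(p_z)-\Phi(Y)}{p_z-Y}
=\sum_j\Phi_j\sum_{i<j}\Bigl(\sum_zc_zp_z^i\Bigr)Y^{j-1-i}
\]
and $\Phi_j$ are the coefficients of $\Phi$. We obtain $W$ from the moments by
one polynomial multiplication. Since $|\Phi'(u)|\ge1$, Lemma~\ref{lem:poly}
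handles the group in $O^*(d)$ time.
\end{proof}

\subsection{Regularized Toeplitz systems}

We use the divide-and-conquer method of~\cite{Morf,BA} on a Cauchy-like
matrix~\cite{GKO}. A Newton step at each node keeps the precision at $O^*(w)$
bits.

\begin{proof}[Proof of Lemma~\ref{lem:num}(b)]
Let $F=\lambda I+\ii T$ and $d=s+1$. We first show how to apply $F^{-1}$ to a
vector in $O^*(d)$ time.

\emph{Cauchy-like form.} Let $\omega=e(1/d)$, $u_i=\omega^i/2$ and
$u'_i=2\omega^i$, with diagonal matrices $U$ and $U'$. Let
$V=(u_i^j)_{0\le i,j<d}$, so that $\norm V\le\sqrt d$ and $\norm{V^{-1}}\le2^d$.
Put $C=VFV^*$. Then $F^{-1}=V^*C^{-1}V$, and Lemma~\ref{lem:poly} lets us apply
$V$ and $V^*$.

Let $Z$ be the lower shift matrix. Then
\[
UC-CU'=(UV-VZ)FV^*+V(ZF-FZ)V^*+VF(ZV^*-V^*U').
\]
The first difference in parentheses is supported on the last column, the third
on the first row, and the second on both. So in $O^*(d)$ time we can write
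$UC-CU'=XY^T$, where $X$ and $Y$ have four columns. That is,
$C=\mathcal C(X,Y)$, where $\mathcal C(X,Y)_{ij}=(XY^T)_{ij}/(u_i-u'_j)$.

The matrix $(1/(u_i-u'_j))$ has entries of magnitude at most $1$, and is a
Toeplitz matrix times a diagonal one. Hence a contiguous block of
$\mathcal C(X,Y)$, or its transpose, can be applied with $O(1)$ polynomial
multiplications.

Multiplying the identity $UC-CU'=XY^T$ by $C^{-1}$ on both sides gives
\begin{equation}\label{eq:inv}
C^{-1}=\mathcal C(C^{-T}Y,\,C^{-1}X)^T .
\end{equation}
Split the indices into two halves. Multiplying the same identity on the left by
$(-C_{21}C_{11}^{-1},\,I)$ and on the right by $\binom{-C_{11}^{-1}C_{12}}{I}$
shows that the Schur complement of $C_{11}$ is
\begin{equation}\label{eq:schur}
\mathcal C\bigl(X_2-C_{21}C_{11}^{-1}X_1,\ Y_2-C_{12}^TC_{11}^{-T}Y_1\bigr).
\end{equation}

\emph{Conditioning.} Call a matrix $C$ \emph{$\gamma$-stable} if
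$\re(p^*Cp)\ge\gamma(\norm p^2+\norm{Cp}^2)$ for all $p$. This implies
$\norm C,\norm{C^{-1}}\le1/\gamma$. The property passes to inverses and to
principal submatrices, and hence to Schur complements. After a perturbation of
norm at most $\gamma/4$, the matrix is still $\gamma/2$-stable. Our $C$ has
$\re(p^*Cp)=\lambda\norm{V^*p}^2$, so it is $2^{-O(w)}$-stable.

\emph{Recursion.} Given $X$ and $Y$ on an interval of indices, we compute
$C^{-1}X$ and $C^{-T}Y$ with error $\eta$, where $C=\mathcal C(X,Y)$. For one
index this is a division. Otherwise we recurse on $C_{11}$, form the generators
in~\eqref{eq:schur} approximately, and recurse on the matrix that these
approximations define. By~\eqref{eq:inv} and the block inversion formula, we can
then apply a matrix $W\approx C^{-1}$, and its transpose, with $O(1)$
polynomial multiplications. We return $W'X$ and $W'^TY$, where $W'=2W-WCW$.

For small enough $\eta$, each level of the recursion at most halves the
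stability and multiplies the norm bound on the generators by $2^{O(w)}$. So all
matrices, inverses and generators have norm at most some $P=2^{O(w\log w)}$ that
does not depend on $\eta$. If both recursive calls have error $\eta$, then
$\norm{W-C^{-1}}\le\eta P^{O(1)}$. Since
\[
W'-C^{-1}=-(W-C^{-1})\,C\,(W-C^{-1}),
\]
the output has error $\eta^2P^{O(1)}$, plus rounding. This is at most $\eta$
if $\eta=P^{-c}$ for a large constant $c$ and we compute with $O(w\log w)$
bits. Each of the $O(\log d)$ levels takes $O^*(d)$ time. The same method
applies $F^{-T}$, since $F^T$ has the same form as $F$.

\emph{Coefficients of $K$.} These are the diagonal sums of $R=F^{-1}$, which we
compute in the manner of~\cite{Mus}. With $O(1)$ solves we find the first row
and column of $R$, and a factorization
\[
RZ-ZR=R(ZF-FZ)R=p\,q^T+p'q'^T .
\]
For $i,j\ge1$ this says $R_{ij}-R_{i-1,j-1}=p_iq_{j-1}+p'_iq'_{j-1}$. So the
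sum of a diagonal is its first entry times its length, plus these differences
weighted by $d-\max(i,j)$. On either side of the main diagonal the weight
depends on only one index. Hence $O(1)$ polynomial multiplications give all
the sums. Lemma~\ref{lem:poly} then evaluates $K$ on groups of $O(s)$ points.
\end{proof}

\subsection{Root finding}

We use the following theorem of Pan~\cite{Pan}, as stated
in~\cite[Theorem 2]{MSW}. Let $p$ have degree $m$, leading coefficient $p_m$,
and all roots in the unit disk, and let $b\ge m\log m$. Then one can compute
$z_1,\dots,z_m$ with
\[
\Bigl\|p-p_m\prod_j(X-z_j)\Bigr\|_1\le2^{-b}\norm p_1
\]
using $m(\log mb)^{O(1)}$ arithmetic operations with precision $O(b)$ bits.
Here $\norm{\cdot}_1$ is the sum of the magnitudes of the coefficients.

\begin{proof}[Proof of Lemma~\ref{lem:num}(c)]
The roots of $P_1=P+X^{2d}/2$ have magnitude at most
$\max(1,2\norm P_1)^{1/d}$. Let $R$ be the least power of two above this bound,
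so that $R^{2d}=2^{O(w)}$. Apply Pan's theorem to $P_1(RX)$ with
$b=O(w\log w)$, and scale back. In $O^*(d)$ time we obtain
$P_2=\frac12\prod_{j\le2d}(X-z_j)$ with $\norm{P_2-P}_1\le1$. We output the
$z_j$.

If $|P(\xi')|\ge3|P(\xi)|+4$, then $|P_2(\xi')|\ge3|P_2(\xi)|$. If every $z_j$
were farther than $2d|\xi-\xi'|$ from $\xi$, we would have $P_2(\xi)\ne0$ and
$|P_2(\xi')/P_2(\xi)|\le(1+1/(2d))^{2d}<3$, a contradiction.
\end{proof}

\end{document}
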